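\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fin}{\mathrm{Fin}_*}
\newcommand{\crs}{\mathrm{cr}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sym}{Sym}

\title{A James--Toda theorem for all spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
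We show that for every suspension $Y$ and every $b\geq 1$ there is a natural $p$-local map
\[
\Omega^b\Sigma^bY\longrightarrow \Omega\Sigma Y
\]
whose composites with the $b$-fold suspension, in either order, are $p^{2b}$ times the single suspension. This extends the desuspension theorems of James and Toda from spheres to arbitrary spaces, with constants independent of the space and of the degree. It follows that the suspension spectral sequence of any space is annihilated by $p^8$ from the second page on, apart from its first two lines. The same map exists at every stage of the Goodwillie tower. For a complex of dimension $d$, we deduce that $p^{9d+6}$ annihilates the double suspension of every homotopy class of degree greater than $d$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{flushright}
\begin{minipage}{0.65\textwidth}
\small\itshape
One side will make you grow taller, and the other side will make you grow shorter.

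\medskip
\hfill --- Lewis Carroll, \textit{Alice's Adventures in Wonderland}
\end{minipage}
\end{flushright}

\medskip

The Freudenthal theorem compares the homotopy groups of a space with those of its suspension, but only up to twice the connectivity. For spheres there is a substitute which holds in every degree, at the price of a bounded amount of torsion. Fix a prime $p$. Homotopy groups will be localized at $p$, and $E$ will denote the suspension.

James \cite{James} and Toda \cite{Toda} proved that
\[
p^2\cdot\pi_{*+2}S^{2k+1}\subseteq E^2\pi_*S^{2k-1}
\]
and deduced that $p^{2k}$ annihilates the torsion of $\pi_*S^{2k+1}$. At odd primes, Cohen, Moore and Neisendorfer \cite{CMN,Neisendorfer} replaced $p^2$ by $p$, using a map $\Omega^2S^{2k+1}\to S^{2k-1}$ which is inverse to the double suspension up to multiplication by $p$. At the prime $2$, Selick \cite{Selick2} saved a factor of $2$ on every other odd sphere. More recently, Nervo \cite{Nervo} transported Gray's map $\Omega^2S^{2kp+1}\to S^{2kp-1}$ to the Goodwillie approximations of spheres, and asked whether calculus can be used to prove the Cohen--Moore--Neisendorfer theorem.

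These results rest on fibrations which exist only for spheres, and for other spaces the analogous statements fail. Suspension kills Whitehead products, which may have infinite order. Even a finite torsion complex can have homotopy classes of unbounded order, by the counterexamples of Huang, Li, Wu and Yang \cite{HLWY} to Moore's conjecture. On the positive side, Stanley \cite{Stanley} obtained exponents for the suspension homomorphism of a given finite complex, and Nervo \cite{NervoMeta} proved an exponent theorem in the metastable category.

Our main result says that a single suspension removes the difference between spheres and other spaces (thm. \ref{main}).

\begin{thmA}[Desuspension map]
Let $b\geq1$ and $Y=\Sigma X$. There is a $p$-local map
\[
\theta\colon\Omega^b\Sigma^bY\longrightarrow\Omega\Sigma Y
\]
natural in the pointed space $X$, together with natural homotopies
\[
\theta\circ E^b\simeq p^{2b}E\qquad\qquad E^b\circ\theta\simeq p^{2b}E
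\]
\end{thmA}

No finiteness or connectivity hypothesis is placed on $X$. On homotopy groups, we obtain a version of the Freudenthal theorem with no restriction on the degree (cors. \ref{groups} and \ref{ehp}).

\begin{thmB}[Freudenthal theorem in all degrees]
Let $X$ be a connected pointed space and $Y=\Sigma X$.
\begin{enumerate}
\item If $x\in\pi_*Y$ and $E^bx=0$, then $p^{2b}Ex=0$.
\item If $x\in\pi_*\Sigma^bY$, then $p^{2b}Ex$ is the $b$-fold suspension of a class in $\pi_*\Sigma Y$.
\item The spectral sequence
$\mathcal{E}^1_{k,*}=\pi_*(\Omega^{k+1}\Sigma^{k+1}X,\Omega^k\Sigma^kX)\Rightarrow\pi_*^sX$
satisfies $p^8\cdot\mathcal{E}^2_{k,*}=0$ for $k\geq2$.
\end{enumerate}
\end{thmB}

For a sphere and $p=2$, the spectral sequence in (3) is the EHP spectral sequence. Since $\theta$ is natural, it also exists at each stage of the Goodwillie tower of the identity, with the same constant (cor. \ref{tower}). A further consequence is an exponent theorem whose bound depends only on the dimension (thm. \ref{dimension}).

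\begin{thmC}[Exponents after two suspensions]
If $X$ is a connected CW complex of dimension $d$ and $t>d$, then
\[
p^{9d+6}\cdot E^2\pi_tX=0
\]
\end{thmC}

The map $\theta$ is constructed by obstruction theory. The functor $\Omega^b\Sigma^b$ is built from configuration spaces, and the obstructions coming from configurations of $r$ points lie in the $r^\mathrm{th}$ cross-effect of the target, in degrees at most linear in $r$. These groups do not vanish. However, a multiple $p^jE$ has Adams filtration $j$, and we show that its $r^\mathrm{th}$ obstruction can be given internal degree about $jr$. For $j$ large, this places every obstruction above a vanishing line. The idea of playing Adams filtration against the dimension of configuration spaces is due to Burklund \cite{Burklund}, who used it stably to construct multiplications on Moore spectra. We implement it unstably by taking connective covers of cross-effects.

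A second idea is needed, because the cross-effects of $\Omega\Sigma$ have rational homotopy and hence no vanishing line. We replace $\Omega\Sigma Y$ by the space of loops $S^1\to S^1\wedge Y$ which commute with the degree $p$ map of the circle. This is reminiscent of James' comparison of the degree $-1$ map with the inversion of loops. On Whitehead products of length $m\geq2$ the two operations differ by $p^m-p$, which is divisible by $p$ exactly once. As a result, the higher cross-effects of the new target behave like homotopy groups with mod $p$ coefficients, and these do have a vanishing line.

For spheres our constants are weaker than the classical ones. In particular, we do not recover the sharp theorem of Cohen--Moore--Neisendorfer, and Nervo's question remains open in that form.

The first section contains two formal results on cross-effects. The second introduces the modified target and proves its vanishing line. In the third section we construct $\theta$, and in the fourth we deduce theorems B and C. The last section discusses how far the statements might be improved.

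\section{Cross-effects}

This section provides the formal part of the argument. We first give a criterion, in terms of cross-effects, for a natural map to extend over $\Omega^b\Sigma^b$. We then show that all the cross-effects of a functor can be made highly connected at once.

We work with $\infty$-categories, so limits and colimits are homotopy invariant. Spaces are not localized unless this is indicated.

\subsection{An extension criterion}

Let $\Fin$ be the category of finite pointed sets, and write $r_+=\{*,1,\dots,r\}$. A functor $F\colon\Fin\to\mathcal{S}$ is \emph{reduced} if $F(*)\simeq *$. The constant functor $*$ is corepresented by the one-point set. Hence reduced functors, and maps between them, are pointed in a unique way.

Collapsing subsets $U\subseteq\{1,\dots,r\}$ to the base point gives a cube $U\mapsto F(r_+\setminus U)$. Its total fiber is the \emph{cross-effect} $\crs_rF$, a pointed space. The functor $\crs_r$ preserves limits, and $\crs_1F=F(S^0)$.

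Let $e_i$ be the endomorphism of $r_+$ which sends $i$ to the base point and fixes the other elements. For a covariant or contravariant functor $A$ from $\Fin$ to abelian groups, let $\crs_rA$ be the summand of $A(r_+)$ cut out by the idempotent $\prod_i(1-e_i)$. The maps of the cube have compatible sections, so $\pi_t\crs_rF\cong\crs_r\pi_tF$ for $t\geq2$.

Set $u_r(T):=T^{\wedge r}$. This functor is the total cofiber of a cube of corepresentable functors, and the Yoneda lemma gives
\begin{equation}\label{yoneda}
\Map(S^d\wedge u_r,F)\simeq\Omega^d\crs_rF
\end{equation}

\begin{prop}\label{extension}
Let $n,b\geq1$, and let $F$ be a reduced functor such that $\pi_d\crs_rF=0$ whenever
\[
r\geq2\qquad\text{and}\qquad nr-1\leq d\leq nr-1+(b-1)(r-1)
\]
Then every natural map $S^n\wedge T\to F(T)$ extends naturally over $\Omega^b\Sigma^b(S^n\wedge T)$.
\end{prop}

\begin{proof}
The space $Y=S^n\wedge T$ is connected. By May's approximation theorem \cite{May}, $\Omega^b\Sigma^bY$ is the colimit of a natural filtration whose first stage is $Y$ and whose $r^\mathrm{th}$ step is a cobase change of
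\begin{equation}\label{may}
\mathrm{Conf}_r(\mathbb{R}^b)\times_{\Sigma_r}\mathrm{FW}_r(Y)\longrightarrow\mathrm{Conf}_r(\mathbb{R}^b)\times_{\Sigma_r}Y^r
\end{equation}
Here $\mathrm{FW}_r(Y)\to Y^r$ is the inclusion of the fat wedge, that is, the $r$-fold pushout product of $*\to Y$.

The configuration space is equivariantly equivalent to a finite free $\Sigma_r$-complex of dimension $(b-1)(r-1)$ \cite{BZ}. Thus \eqref{may} is a finite composite of cobase changes of pushout products
\[
(S^{e-1}\to *)\,\square\,(*\to Y)^{\square r}\qquad 0\leq e\leq(b-1)(r-1)
\]
The map $*\to Y$ is itself a cobase change of $S^{n-1}\wedge T\to *$. Pushout products preserve cobase changes in each variable, and the pushout product of $A\to *$ and $B\to *$ is the map from the join of $A$ and $B$ to a point. The join of $S^{e-1}$ with $r$ copies of $S^{n-1}\wedge T$ is naturally $S^{nr-1+e}\wedge u_r(T)$.

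We conclude that the functor $\Omega^b\Sigma^bY$ is obtained from $Y$ by successively coning off maps from functors $S^d\wedge u_r$, with $r$ and $d$ as in the statement. By \eqref{yoneda}, the obstruction to extending over such a cone lies in $\pi_d\crs_rF=0$.
\end{proof}

\subsection{Connective covers}

For a pointed space $Z$, write $\tau_{\geq c}Z$ for its $(c-1)$-connected cover, which is the fiber of $Z\to\tau_{<c}Z$.

\begin{prop}\label{cover}
Let $\kappa\geq2$ and set $c_r:=r(\kappa-1)+1$. There is an endofunctor $F\mapsto F\langle\kappa\rangle$ of reduced functors, with a natural map $F\langle\kappa\rangle\to F$ which induces equivalences
\[
\crs_r(F\langle\kappa\rangle)\simeq\tau_{\geq c_r}\crs_rF\qquad r\geq1
\]
\end{prop}

\begin{proof}
Let $\mathcal{C}$ be the subcategory of reduced functors generated under pointed colimits by the objects $S^{c_m}\wedge u_m$ with $m\geq1$. Let $F\langle\kappa\rangle\to F$ be the coreflection onto $\mathcal{C}$. By \eqref{yoneda}, it induces an equivalence on $\Omega^{c_r}\crs_r$. It remains to show that $\crs_rG$ is $(c_r-1)$-connected for every $G\in\mathcal{C}$.

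For a nonempty subset $V\subseteq\{1,\dots,r\}$, consider the face of the cube $U\mapsto G(r_+\setminus U)$ given by $U\subseteq V$. We claim that the values of $G$ are simply connected, and that the total cofiber of this face has no reduced homology in degrees $\leq\kappa|V|$. Both properties are preserved by pointed colimits, so we may take $G=S^{c_m}\wedge u_m$. The maps of the face are split surjective. Hence the homology of the total cofiber is the joint kernel of the $e_i$ with $i\in V$ on $\tilde H_*G(r_+)$, shifted up by $|V|$. This kernel lies in degree $c_m$, and has as a basis the words of length $m$ in $1,\dots,r$ which contain every letter of $V$. It is zero unless $m\geq|V|$, and in that case $c_m+|V|\geq\kappa|V|+1$. The claim follows, and shows that the face is $\kappa|V|$-cocartesian.

We now use Goodwillie's higher Blakers--Massey theorem \cite[thm. 2.5]{GoodwillieII}. It states that if these faces of an $r$-cube are $k(V)$-cocartesian, with $k$ monotone, then the cube is $k'$-cartesian, where $k'$ is the minimum of $1-r+\sum_\alpha k(V_\alpha)$ over all partitions $\{V_\alpha\}$ of $\{1,\dots,r\}$. In our case $k'=1-r+\kappa r=c_r$, so the total fiber is $(c_r-1)$-connected.
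\end{proof}

\section{Eigenloops}

In this section we construct the modified target and prove that the Bousfield--Kan spectral sequences of its higher cross-effects have a vanishing line. The first subsection defines the functor. The second proves a vanishing line for homotopy with mod $p$ coefficients, and the third compares the two.

Throughout the section we fix $n\geq1$ and a pointed map $\phi\colon S^1\to S^1$ of degree $p$. We write $M$ for its cofiber.

\subsection{The functor and its resolution}

\begin{definition}
Let $Z$ be a pointed space with a self-map $f$. Its space of \emph{eigenloops} is the equalizer
\[
K(Z):=\mathrm{eq}\bigl(f_*,\phi^*\colon\Omega Z\rightrightarrows\Omega Z\bigr)
\]
where $f_*(\gamma)=f\circ\gamma$ and $\phi^*(\gamma)=\gamma\circ\phi$.
\end{definition}

The functor $K$ preserves limits of spaces with self-maps. We apply it to
\[
W(T):=S^1\wedge S^n\wedge T\qquad f:=\phi\wedge1
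\]
and to spaces obtained functorially from $W(T)$, always with the induced self-map. The loop $z\mapsto z\wedge y$ is equalized on the nose, so the suspension map factors as
\begin{equation}\label{unit}
S^n\wedge T\longrightarrow K(W(T))\longrightarrow\Omega W(T)
\end{equation}

Let $G^\bullet:=\Fp^{\bullet+1}W$ be the Bousfield--Kan resolution \cite{BK}, obtained by iterating the monad $\Fp(-)=\Omega^\infty(H\Fp\wedge\Sigma^\infty-)$. Its totalization is the $p$-completion $W^\wedge_p$. Set
\[
K^\bullet:=K(G^\bullet)
\]
This is a cosimplicial reduced functor, and $\Tot K^\bullet\simeq K(W^\wedge_p)$.

\begin{lem}\label{finite}
For $t\geq1$, the groups $\pi_tK^s(T)$ are finite $\Fp$-vector spaces.
\end{lem}

\begin{proof}
The space $G^s(T)$ underlies an $H\Fp$-module of finite type. Both $f_*$ and $\phi^*$ are module maps, so their equalizer can be formed in modules.
\end{proof}

The next lemma will let us pass from completion to localization.

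\begin{lem}\label{local}
For $r\geq2$, the map $\crs_rK(W_{(p)})\to\crs_rK(W^\wedge_p)$ has contractible fiber.
\end{lem}

\begin{proof}
The fiber is $K(Z)$, where $Z$ is the fiber of $\crs_rW_{(p)}\to\crs_rW^\wedge_p$. The space $Z$ is simply connected, with
\[
\pi_iZ\cong\pi_{i+1}\crs_rW\otimes\mathbb{Z}_p/\mathbb{Z}_{(p)}
\]
and $\mathbb{Z}_p/\mathbb{Z}_{(p)}$ is a rational vector space. The rational homotopy of the wedge of spheres $W(r_+)$ is spanned by iterated Whitehead products of the inclusions. Those of length $m$ lie in degree $nm+1$, and $f$ multiplies them by $p^m$. Only lengths $m\geq r\geq2$ occur in the cross-effect. Hence $f_*-p$ is invertible on $\pi_*Z$, and $K(Z)$ is contractible.
\end{proof}

\subsection{A vanishing line mod $p$}

The results of this subsection are unstable variants of Adams' vanishing theorem \cite{Adams}, proved with the composite functor spectral sequence of Miller \cite[sec. 2]{Miller}. We give the proofs because we need bounds for each cross-effect separately. Cohomology has coefficients in $\Fp$, and $\beta=Sq^1$ at $p=2$.

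Let $\mathcal{V}$ be the abelian category of modules over the Steenrod algebra which are concentrated in degrees $\geq2$ and satisfy
\[
Sq^ix=0\ \text{ for }i\geq|x|\quad(p=2)\qquad\qquad P^ix=0\ \text{ for }2i\geq|x|\quad(p>2)
\]
The indecomposables $Q$ of a simply connected unstable algebra lie in $\mathcal{V}$, and $Q$ is left adjoint to the square-zero algebra functor. Hence $Q(d):=QH^*K(\Fp,d)$ is the free object of $\mathcal{V}$ on a class $\iota_d$ of degree $d$.

\begin{lem}\label{ext}
Let $N,N'\in\mathcal{V}$. Suppose that $N$ is concentrated in degrees $\geq d$, that $N'$ is concentrated in degrees $\leq e$, and that $\beta$ is exact on $N'$. If $e<d+(2p-2)a$, then $\Ext^a_{\mathcal{V}}(N,N')=0$.
\end{lem}

\begin{proof}
By Cartan and Serre, a basis of $Q(k)$ consists of the admissible monomials on $\iota_k$ in which the leftmost $Sq^i$, respectively the leftmost $P^i$, is applied to a class of degree greater than $i$, respectively $2i$. For $k\geq2$, the map $Q(k+1)\to Q(k)$ sending $\iota_{k+1}$ to $\beta\iota_k$ kills the basis elements which end in $\beta$. It takes the other basis elements bijectively to the basis elements of $Q(k)$ which end in $\beta$. Therefore
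\[
\cdots\longrightarrow Q(k+2)\longrightarrow Q(k+1)\longrightarrow Q(k)
\]
is a projective resolution of a module $Z(k)$. Apart from $\iota_k$, this module is concentrated in degrees $\geq k+2p-2$. Applying $\Hom_{\mathcal{V}}(-,N')$ to the resolution gives the complex $(N'^{\geq k},\beta)$. Thus $\Ext^a_{\mathcal{V}}(Z(k),N')=0$ for $a>0$.

We argue by induction on $a$, the case $a=0$ being clear. A module concentrated in degrees $>e$ has a projective resolution in those degrees, and so has no $\Ext$ into $N'$. Filtering $N$ by degree, we may therefore assume that $N=\Sigma^k\Fp$ with $k\geq d$. For $a>0$, the group $\Ext^a_{\mathcal{V}}(N,N')$ is then a quotient of $\Ext^{a-1}_{\mathcal{V}}(N_1,N')$, where $N_1$ is the kernel of $Z(k)\to\Sigma^k\Fp$. Since $N_1$ is concentrated in degrees $\geq d+2p-2$, this group is zero by induction.
\end{proof}

\begin{prop}\label{modp}
Let $t\geq2$ and $r\geq1$. If $\pi^s\crs_r[\Sigma^tM,G^\bullet]\neq0$, then there are integers $a\geq0$ and $m\geq r$ such that
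\[
s\leq a+m-1\qquad\qquad t+2\geq(n+1)m+(2p-2)a
\]
\end{prop}

\begin{proof}
Set $H_\bullet:=H^*G^\bullet$ and $N':=\tilde H^*\Sigma^tM$. Each $G^s$ is a product of mod $p$ Eilenberg--Mac Lane spaces of finite type, and $\Sigma^tM$ is a suspension. Hence
\[
[\Sigma^tM,G^\bullet]\cong\Hom_{\mathcal{V}}(QH_\bullet,N')
\]
as cosimplicial groups, naturally in $T$. The modules $QH_s$ are projective, and so are their summands $\crs_rQH_s$. Writing $L_q:=\pi_qQH_\bullet$, we obtain a spectral sequence
\[
\Ext^a_{\mathcal{V}}(\crs_rL_q,N')\Longrightarrow\pi^{a+q}\crs_r[\Sigma^tM,G^\bullet]
\]

We claim that $\crs_rL_q$ is concentrated in degrees $\geq(n+1)m$, where $m:=\max(r,q+1)$. The augmentation $H_\bullet\to H^*W$ has an extra degeneracy, and each $H_s$ is free as a graded commutative algebra. Thus $L_q$ is the $q^\mathrm{th}$ derived functor of indecomposables of the graded commutative algebra $H^*W$, naturally in $T$. We may compute it with the cotriple resolution instead. Let $I:=\tilde H^*W$, which is concentrated in degree $n+1$, and let $\Sym_+$ be the free nonunital graded commutative algebra functor. The indecomposables of the cotriple resolution are $\Sym_+^{\circ q}(I)$ in simplicial degree $q$.

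In internal degree $(n+1)l$, the group $\Sym_+^{\circ q}(I)$ is a natural quotient of a sum of copies of $I^{\otimes l}$, indexed by rooted trees with $q$ levels of vertices and $l$ leaves. If $l<r$, then $\crs_r(I^{\otimes l})=0$. If $l\leq q$, then every such tree has a level on which no vertex branches, so the corresponding simplices are degenerate. This proves the claim.

The module $N'$ is concentrated in degrees $t+1$ and $t+2$, and $\beta$ is exact on it. If the abutment is nonzero in degree $s$, then lemma \ref{ext} provides $a$ and $q$ with $a+q=s$ and $t+2\geq(n+1)m+(2p-2)a$. Since $q\leq m-1$, the result follows.
\end{proof}

\subsection{The cross-effects of the resolution}

We now show that on higher cross-effects the self-map $f$ can be ignored, so that only the degree $p$ map of the loop coordinate remains.

\begin{prop}\label{compare}
For $r,t\geq2$ there is an isomorphism of cosimplicial abelian groups
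\[
\pi_t\crs_rK^\bullet\cong\crs_r[\Sigma^tM,G^\bullet]
\]
\end{prop}

\begin{proof}
Suppose that a map $g\colon A\to B$ of cosimplicial pointed spaces is zero on $\pi_t$ and $\pi_{t+1}$. Then
\[
0\longrightarrow\pi_{t+1}B\longrightarrow\pi_t\fib(g)\longrightarrow\pi_tA\longrightarrow0
\]
defines a class $[g]\in\Ext^1(\pi_tA,\pi_{t+1}B)$ in the category of cosimplicial abelian groups. These classes satisfy $[hgk]=h_*k^*[g]$ and are compatible with products. If $B$ is a cosimplicial loop space, it follows that $[g\cdot g']=[g]+[g']$, where the dot denotes pointwise multiplication.

Set $Z:=\crs_rG^\bullet$. On the wedge $W(r_+)=S^{n+1}\vee\dots\vee S^{n+1}$ we have $f=f'f''$, where $f'$ applies $\phi\wedge1$ to the first summand only, and $f''$ applies it to the other summands. Both maps act on the cube defining $\crs_r$, and hence on $Z$. In mod $p$ homology, $f'$ agrees with $e_1$ and $f''$ agrees with $e_2\cdots e_r$. The functor $\Fp(-)$ takes maps which agree in mod $p$ homology to homotopic maps, and therefore so does $\Fp^{s+1}(-)$. The $e_i$ vanish on $\pi_*Z$, and $r\geq2$, so both $f'$ and $f''$ are zero on $\pi_*Z$. For the induced self-maps of $\Omega Z$ we conclude that
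\[
[f_*]=(f'_*)_*[f''_*]=0
\]

Let $\psi\colon\Omega Z\to\Omega Z$ be the pointwise inverse of $\phi^*$. It induces multiplication by $-p$ on homotopy groups, which is zero. Since $\Omega Z$ is a group object, $\crs_rK^\bullet=K(Z)$ is the fiber of $f_*\cdot\psi$. We have $[f_*\cdot\psi]=[\psi]$, and so $\pi_tK(Z)\cong\pi_t\fib(\psi)$. Finally, $\fib(\psi)\simeq\fib(\phi^*)\simeq\Map_*(M,Z)$.
\end{proof}

\begin{cor}\label{line}
Let $b\geq1$, and set
\[
\mu:=\min(n,2p-3)\qquad\qquad j:=b+1+\lceil(b-1)/\mu\rceil
\]
Then $\pi^s\pi_t\crs_rK^\bullet=0$ whenever
\[
r\geq2\qquad t\geq r(n+j-1)+1\qquad t-s\leq nr-1+(b-1)(r-1)
\]
\end{cor}

\begin{proof}
Suppose that the group is nonzero, and set $d:=t-s$. Take $a$ and $m$ as provided by propositions \ref{compare} and \ref{modp}. Subtracting the two inequalities gives $d\geq nm+(2p-3)a-1$. Hence
\[
(b-1)(r-1)\geq d-nr+1\geq n(m-r)+(2p-3)a\geq\mu(m-r+a)\geq\mu(s-r+1)
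\]
Thus $s\leq(r-1)(1+(b-1)/\mu)$, and
\[
t=d+s\leq nr-1+(r-1)\bigl(b+(b-1)/\mu\bigr)\leq nr-1+(r-1)(j-1)
\]
This contradicts the lower bound on $t$.
\end{proof}

\section{The desuspension map}

We now combine the two previous sections. The first subsection proves the main theorem, and the second illustrates it on spheres.

\subsection{The construction}

An isometric embedding $\mathbb{R}^k\to\mathbb{R}^{k+c}$ induces a natural map $\Omega^k\Sigma^k\to\Omega^{k+c}\Sigma^{k+c}$. For $c>0$ the space of such embeddings is connected, so this map is independent of the embedding up to natural homotopy. We denote it by $E^c$. We write $p^jE$ for the composite of $E$ with the $p^j$-power map of a loop coordinate.

\begin{thm}[Desuspension map]\label{main}
Let $n,b\geq1$, and let $j$ be as in corollary \ref{line}. For $Y=\Sigma^nX$ there is a map
\[
\theta\colon\Omega^b\Sigma^bY\longrightarrow\Omega(\Sigma Y)_{(p)}
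\]
natural in the pointed space $X$, with natural homotopies $\theta\circ E^b\simeq p^jE$ and $E^b\circ\theta\simeq p^jE$ after localization at $p$.
\end{thm}

For $n=1$ we have $j=2b$, which is theorem A.

\begin{proof}
Set $\kappa:=n+j$, and let $c_r=r(n+j-1)+1$ be as in proposition \ref{cover}. Define reduced functors
\[
\tilde F:=\Tot\bigl(K^\bullet\langle\kappa\rangle\bigr)\qquad\qquad F:=\tilde F\times_{K(W^\wedge_p)}K(W_{(p)})
\]

\emph{Step 1: the higher cross-effects of $F$.} Let $r\geq2$ and $1\leq d\leq nr-1+(b-1)(r-1)$. We show that $\pi_d\crs_rF=0$. By proposition \ref{cover},
\[
\crs_r\tilde F\simeq\Tot\tau_{\geq c_r}\crs_rK^\bullet
\]
The second page of the Bousfield--Kan spectral sequence of this totalization is $\pi^s\pi_t\crs_rK^\bullet$ for $t\geq c_r$, and is zero for $t<c_r$. By corollary \ref{line}, it vanishes for $t-s=d$. The partial totalizations have finite homotopy groups by lemma \ref{finite}, so there is no $\lim^1$ term, and $\pi_d\crs_r\tilde F=0$ \cite[IX.5, X.6]{BK}. By lemma \ref{local}, the map $\crs_rF\to\crs_r\tilde F$ has contractible fiber. Hence $\pi_d\crs_rF=0$.

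\emph{Step 2: the first cross-effect.} Since $c_1=\kappa$, there is a fiber sequence
\[
F(S^0)\longrightarrow K(S^{n+1}_{(p)})\longrightarrow\Tot\tau_{<\kappa}K^\bullet(S^0)
\]
The tower of partial totalizations gives $\pi_n$ of the base a finite filtration. Its quotients are subquotients of the groups $\pi_{n+s}K^s(S^0)$ with $n+s<\kappa$, that is, with $0\leq s<j$. These groups have exponent $p$ by lemma \ref{finite}, so $\pi_n$ of the base has exponent dividing $p^j$.

Let $\iota\in\pi_nK(S^{n+1}_{(p)})$ be the class given by \eqref{unit}. Its $p^j$-th power therefore lifts to $\pi_nF(S^0)$. By \eqref{yoneda}, the lift is a natural map $S^n\wedge T\to F(T)$ whose composite with $F\to K(W_{(p)})\to\Omega W_{(p)}$ is $p^jE$.

\emph{Step 3: the map $\theta$.} By step 1 and proposition \ref{extension}, this natural map extends over $\Omega^b\Sigma^b(S^n\wedge T)$. We define $\theta$ on finite pointed sets as the composite
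\[
\Omega^b\Sigma^b(S^n\wedge T)\longrightarrow F(T)\longrightarrow K(W(T)_{(p)})\longrightarrow\Omega W(T)_{(p)}
\]
It satisfies $\theta\circ E^b\simeq p^jE$ by construction.

The $\infty$-category of pointed spaces is freely generated by $\Fin$ under sifted colimits. The functors $X\mapsto\Sigma^nX$ and $X\mapsto\Omega^b\Sigma^b\Sigma^nX$ preserve sifted colimits, the latter by May's approximation theorem. They are therefore left Kan extended from $\Fin$ \cite[prop. 5.5.8.15]{HTT}. It follows that $\theta$ and the homotopy $\theta\circ E^b\simeq p^jE$ extend to all pointed spaces $X$.

\emph{Step 4: the other composite.} Every reduced functor $\Phi$ of pointed spaces has an assembly map $\alpha\colon\Phi(X)\to\Omega^b\Phi(\Sigma^bX)$, which is natural in $\Phi$. Thus
\[
\alpha\circ\theta_X\simeq\Omega^b\theta_{\Sigma^bX}\circ\alpha
\]
For the source and for the target of $\theta$, the assembly map is $E^b$. The left-hand side is therefore $E^b\circ\theta_X$. On the right, $\alpha$ is naturally homotopic to $\Omega^b$ of the map $E^b\colon\Sigma^bY\to\Omega^b\Sigma^b\Sigma^bY$, since the two differ only in the choice of an embedding $\mathbb{R}^b\to\mathbb{R}^{2b}$. The right-hand side is therefore $\Omega^b(\theta_{\Sigma^bX}\circ E^b)\simeq p^jE$.
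\end{proof}

\subsection{The case of spheres}

The construction shows slightly more than the statement, since $\theta$ factors through the space of eigenloops. This already gives an exponent theorem for spheres.

\begin{ex}
Take $n=1$ and $X=S^0$. Let $x\in\pi_tS^{b+1}$ with $t>b+1$, and let $y:=\theta(x)\in\pi_{t-b+1}S^2$. Since $y$ lifts to $K(S^2_{(p)})$, we have $f_*y=py$. On the other hand, $y$ factors through the Hopf map, so $f_*y=p^2y$. Hence $py=0$, and the relation $E^by=p^{2b}Ex$ gives
\[
p^{2b+1}Ex=0
\]
This argument uses neither the James and Toda fibrations nor the homotopy theory of Moore spaces.
\end{ex}

\section{Applications}

We draw three consequences of the main theorem. The first concerns the suspension filtration of a space, the second its Goodwillie tower, and the third the homotopy groups of finite-dimensional complexes. From now on everything is localized at $p$.

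\subsection{The suspension filtration}

\begin{cor}\label{groups}
Let $X$ be a connected pointed space and $Y=\Sigma X$.
\begin{enumerate}
\item If $x\in\pi_tY$ and $E^bx=0$, then $p^{2b}Ex=0$.
\item If $x\in\pi_{t+b}\Sigma^bY$, then $p^{2b}Ex=E^by$ for some $y\in\pi_{t+1}\Sigma Y$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), we have $p^{2b}Ex=\theta(E^bx)$. For (2), take $y=\theta(x)$.
\end{proof}

\begin{cor}\label{ehp}
For a connected pointed space $X$, the spectral sequence
\[
\mathcal{E}^1_{k,*}=\pi_*(\Omega^{k+1}\Sigma^{k+1}X,\Omega^k\Sigma^kX)\Longrightarrow\pi_*^sX
\]
satisfies $p^8\cdot\mathcal{E}^2_{k,*}=0$ for all $k\geq2$.
\end{cor}

\begin{proof}
Let $J_k\subseteq\pi_*\Omega^k\Sigma^kX$ be the image of $E$. The derived exact couple gives exact sequences
\[
J_{k+1}\xrightarrow{E}J_{k+2}\longrightarrow\mathcal{E}^2_{k,*}\longrightarrow J_k\xrightarrow{E}J_{k+1}
\]
Apply corollary \ref{groups} with $b=2$ and $Y=\Sigma^{k-1}X$. Part (1) says that $p^4$ annihilates the kernel of the last map. Part (2) says that $p^4$ annihilates the cokernel of the first.
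\end{proof}

\subsection{Goodwillie towers}

Let $I$ be the identity functor of pointed spaces. We write $P_mI$ for its $m$-excisive approximation and $\partial_mI$ for its $m^\mathrm{th}$ derivative \cite{GoodwillieIII}.

\begin{cor}\label{tower}
For every $m\geq1$ and every suspension $Y$, there is a map
\[
\theta\colon\Omega^bP_mI(\Sigma^bY)\longrightarrow\Omega P_mI(\Sigma Y)
\]
compatible with the maps of the tower, whose composites with $E^b$ in either order are $p^{2b}E$.
\end{cor}

\begin{proof}
Apply $P_m$ to the natural transformation and the homotopies of theorem \ref{main}, viewed as functors of $X$. The construction $P_m$ preserves finite limits, hence loop objects and their power maps, and it commutes with precomposition by $\Sigma$.
\end{proof}

\begin{rem}
Let $\bar\sigma$ be the reduced standard representation of $\Sigma_m$, with Euler class $e\colon S^0\to S^{\bar\sigma}$. Passing to derivatives gives a map of spectra with $\Sigma_m$-action
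\[
\partial_mI\wedge S^{b\bar\sigma}\longrightarrow\partial_mI\wedge S^{\bar\sigma}
\]
whose composite with $e^b$ is $p^{2b}e$. Thus on $\partial_mI$ the class $p^{2b}e$ is divisible by $e^b$, with a constant independent of $m$.
\end{rem}

\subsection{Finite-dimensional complexes}

Corollary \ref{groups} converts a bound which holds after many suspensions into one which holds after two. To obtain the former we compare a complex with a wedge of Moore spaces. Sharper estimates of the kind used in the next lemma are due to Mathew \cite{Mathew}.

\begin{lem}\label{moore}
Let $X$ be a finite connected complex of dimension $\leq d$, and let $B$ be a wedge of Moore spaces of dimension $\leq d$ with the same homology. Then $p^{3d}$ times the identity of $\Sigma^dX$ factors through $\Sigma^dB$.
\end{lem}

\begin{proof}
Let $R:=\tau_{\leq d}\mathbb{S}$, and let $h\colon R\to H\mathbb{Z}$ be the truncation. By Cartan \cite{Cartan}, the groups $H_i(H\mathbb{Z})$ are annihilated by $p$ for $i>0$. Hence so are the groups $H^{i+1}(H\mathbb{Z};\pi_i\mathbb{S})$, and the boundary map $H\mathbb{Z}\to\Sigma\tau_{[1,d]}\mathbb{S}$ is annihilated by $p^d$. We obtain a map $s\colon H\mathbb{Z}\to R$ with $hs=p^d$. A self-map of $R$ is determined by its effect on $\pi_0$, so $sh=p^d$ as well.

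If $A$ and $A'$ are spectra with cells in dimensions $0$ to $d$, then $[A,A']\cong[A,R\wedge A']$. Therefore $p^d$ annihilates the kernel and the cokernel of
\[
[A,A']\longrightarrow[A,H\mathbb{Z}\wedge A']\cong[H\mathbb{Z}\wedge A,H\mathbb{Z}\wedge A']_{H\mathbb{Z}}
\]
Choose an equivalence of $H\mathbb{Z}$-modules $\gamma\colon H\mathbb{Z}\wedge X\simeq H\mathbb{Z}\wedge B$, and stable maps $u\colon X\to B$ and $v\colon B\to X$ lifting $p^d\gamma$ and $p^d\gamma^{-1}$. Then $v\circ(p^du)=p^{3d}$. By the Freudenthal theorem, these maps and this relation are realized after $d$ suspensions.
\end{proof}

\begin{thm}[Exponents after two suspensions]\label{dimension}
If $X$ is a connected CW complex of dimension $d$, and $x\in\pi_tX$ with $t>d$, then $p^{9d+6}E^2x=0$.
\end{thm}

\begin{proof}
By compactness we may assume that $X$ is finite. We use two standard facts.

First, if $A$ is a finite wedge of spheres of dimensions between $2$ and $k$, then $p^kE\pi_iA=0$ for $i>k$. For one sphere this follows from the exponent theorem of James and Toda recalled in the introduction, applied to the sphere or to its suspension, whichever is odd. The general case follows from Hilton's theorem \cite{Hilton}, because Whitehead products suspend to zero.

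Second, if $A\to Z\to C$ is a cofiber sequence and $z\in\pi_iZ$ maps to zero in $C$, then $Ez$ comes from $\pi_{i+1}\Sigma A$. Indeed, a nullhomotopy gives a map from the cofiber sequence $S^i\to *\to S^{i+1}\to S^{i+1}$ to the cofiber sequence $Z\to C\to\Sigma A\to\Sigma Z$.

By lemma \ref{moore}, the class $p^{3d}E^dx$ is the image of some $y\in\pi_{t+d}\Sigma^dB$. There is a cofiber sequence $A\to\Sigma^dB\to C$ in which $A$ and $C$ are wedges of spheres of dimensions between $2$ and $2d$. By the first fact, $p^{2d}Ey$ maps to zero in $\Sigma C$. By the second, $p^{2d}E^2y$ comes from $\Sigma^2A$. The first fact then gives $p^{4d+2}E^3y=0$, and therefore
\[
p^{7d+2}E^{d+3}x=0
\]
Finally, apply part (1) of corollary \ref{groups} to the class $p^{7d+2}Ex\in\pi_{t+1}\Sigma X$, with $b=d+2$. This gives $p^{9d+6}E^2x=0$.
\end{proof}

\section{Future directions}

The form of theorem A is largely forced, but its constant is probably not optimal. We end with two questions about possible improvements.

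\subsection{The constant}

The exponent $j$ must grow linearly with $b$. To see this, let $p$ be odd. Gray \cite{Gray} constructed classes $x\in\pi_*S^{2k+1}$ whose stabilizations have order $p^k$. Take $Y=S^2$ and $b=2k-1$. Then $p^jEx$ desuspends to $S^3$, whose torsion has exponent $p$ by Selick \cite{Selick3}. Hence any valid exponent satisfies $j\geq(b-1)/2$. For highly suspended spaces, theorem \ref{main} gives
\[
j\leq\tfrac{2p-2}{2p-3}\,b+2
\]
so at large primes the two bounds differ by a factor of about two.

\begin{ques}
Does theorem A hold with $p^{b/2+O(1)}$ in place of $p^{2b}$?
\end{ques}

At odd primes this would be a Cohen--Moore--Neisendorfer theorem for all spaces. At $p=2$ it would imply the Barratt--Mahowald conjecture on the exponents of spheres, up to a bounded factor.

\subsection{The suspension hypothesis}

The target of $\theta$ cannot be replaced by $Y$, because the Whitehead square of an even sphere has infinite order and suspends to zero. The role of the hypothesis that $Y$ is a suspension is less clear. Our proof needs it, since the slope $\mu$ of the vanishing line degenerates when $n=0$.

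\begin{ques}
Is there a constant $c$ such that $E^2x=0$ implies $p^cEx=0$, for every connected space $X$ and every $x\in\pi_*X$?
\end{ques}

A positive answer would extend part (1) of theorem B to all connected spaces. It would also show that, for every connected H-space, the kernel of $E^b$ is annihilated by $p^{2b+c}$.

\end{document}
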